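# Geometry of Cohomology Support Loci for Local Systems of Arbitrary Rank

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction

I. Preliminaries on norms: 1. Splitting lemmas. 2. Tame norms. 3. Local models.

II. Gradings: 1. Stokes structures. 2. Approximate gradings.

III. Bending: 1. A vanishing lemma. 2. Main theorem.

IV. Structure of the loci: 1. Moments. 2. Chains.

References

## Introduction

Let $X$ be the complement of a normal crossing divisor $D$ in a connected compact Kähler manifold $\bar X$, and let $k$ be an algebraically closed field of any characteristic. Semisimple local systems of rank $n$ on $X$ form an affine variety $H^1(X,GL_n(k))_{ss}$. It contains the closed subsets
$$\Sigma^i_m(X,GL_n(k))=\{\rho\mid \dim H^i(X,(k^n)_\rho)\ge m\}.$$

For $n=1$ and $k=\mathbb C$, the components of these sets are translates of subtori. This goes back to Green and Lazarsfeld [GL] for compact $X$; see also Simpson [S]. Arapura [A] proved it when $X=\bar X$ or $H^1(\bar X,\mathbb C)=0$, and Budur and Wang [BW] removed this hypothesis. In higher rank the components are usually not tori. Tran [T] has studied the rank two loci of projective varieties. Our purpose is to extend the subtorus theorem to all ranks.

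A *$\mathbb G_m$-curve* in a variety $W$ is a morphism $\mathbb G_m\to W$. A *chain* is a sequence of such curves in which each meets the next. In chapter IV we prove:

**Theorem.** *Suppose that $X=\bar X$, or that $\bar X$ is projective, or that $n=1$. Let $W$ be an irreducible component of $\Sigma^i_m(X,GL_n(k))$, and let $d=\dim W$. Then two general points of $W$ are joined by a chain of at most $d$ $\mathbb G_m$-curves in $W$.*

For $n=1$ this says that $W$ is a translate of a subtorus. The example $(\mathbb C^*)^d$ shows that the length of the chain is optimal. Taking $m=0$ gives the result for every component of the character variety. Over $\mathbb C$ it follows that $W$ has zero Kobayashi pseudodistance, and that its resolutions have logarithmic Kodaira dimension at most $0$. This agrees with the expectation that character varieties are log Calabi–Yau, which is known for certain character varieties of curves [W, Su].

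With no restriction on $X$ or $n$ we obtain a relative version.

**Theorem.** *Let $W$ be an irreducible component of $\Sigma^i_m(X,GL_n(k))$. Consider the map on $W$ which records the characteristic polynomials of the monodromy about the components of $D$. The conclusion of the first theorem holds for each irreducible component of a general fibre of this map.*

We do not prove the first theorem when $X$ is noncompact, $\bar X$ is not projective and $n>1$. The only missing ingredient is the existence theorem I.2.1(c) in that setting. We also leave open whether $W$ is dominated by a single torus.

The proof regards a generic point of $W$ as a local system $V$ over a valued field. A pluriharmonic norm on $V$ determines a multivalued one-form $\lambda$ (chapter I). We approximate $\operatorname{Im}\int\lambda$ by a multivalued map $h$ to a circle. In chapter II the fibres of $V$ are decomposed, to first order, according to the values of $h$. In chapter III this decomposition is made exact. It can then be twisted by a character of the circle, which deforms $V$ along a $\mathbb G_m$-curve inside the support locus. In chapter IV a class in $K_2$ shows that there are enough of these curves.

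Several ideas are borrowed. Valuations were applied to support loci by Delzant [D]. The deformation generalizes bending [JM, Go]. The decomposition is modelled on spectral networks [GMN] and on wall-crossing for holomorphic one-forms [KoS]. The class in $K_2$ is the familiar refinement of the symplectic form on a character variety [FG].

### Notation and terminology

$K$ denotes a field complete for a discrete absolute value. Its residue field is given the trivial absolute value. Norms are ultrametric. Over either field, any two norms have a common orthogonal basis. A sum $V'\oplus V''$ is orthogonal exactly when $\|w'\wedge w''\|=\|w'\|\,\|w''\|$ for generators $w',w''$ of the two determinants.

We may assume that $D$ has simple normal crossings. $B$ denotes a small polydisc centred at a point $x_0\in\bar X$, in which $D=\{z_1\cdots z_l=0\}$; we allow $l=0$. The universal cover of $B\cap X$ is convex in the coordinates $\log z_1,\dots,\log z_l,z_{l+1},\dots$. Lengths on $X$ are measured with a hermitian metric on $T\bar X(-\log D)$. This metric is complete. The *local eigenvalues* of a local system are the eigenvalues of its monodromy about the components of $D$.

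## I. Preliminaries on Norms

### 1. Splitting lemmas

Let $V$ be a local system on a complex manifold, over $K$ or its residue field. A locally Lipschitz family of norms on $V$ is *pluriharmonic* if the following holds off a closed set of Hausdorff codimension at least $2$. Locally there is a flat basis $s_i$, orthogonal at every point, with $\log\|s_i\|=\operatorname{Re}g_i$ and $g_i$ holomorphic. Points with this property are called *regular*, and the forms $dg_i$ are the *slopes*.

For a flat section $s$, the rate of change of $\log\|s\|$ in a direction $v$ lies between the extreme values of $\operatorname{Re}dg_i(v)$. This is clear along regular segments, and the resulting bounds extend to all segments by continuity.

**Lemma 1.1.** *Let $V'\subset V$ be a sub local system, and let $w$ be a local generator of $\det V'$. If $\log\|w\|$ is pluriharmonic on the regular set, then the norm on $V'$ is pluriharmonic, with slopes among those of $V$. This applies to any orthogonal summand of $V$.*

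**Proof.** Near a regular point $x$ write $w=\sum c_Is_I$, and choose $I$ with $\|c_Is_I\|=\|w\|$ at $x$. By the maximum principle, equality holds near $x$. The projection of $V'$ to the span of the $s_i$, $i\in I$, has norm at most $1$, and its determinant has norm $1$. Hence it is an isometry near $x$.

For complementary orthogonal summands, the two functions $\log\|w\|$ are plurisubharmonic and their sum is pluriharmonic. So each is pluriharmonic. ∎

The next lemma is a variant of the results on noncritical paths in [KNPS].

**Lemma 1.2.** *Suppose that the manifold is a convex open subset of a complex vector space and that the slopes are bounded. Let $v$ be a constant real vector, and suppose that all slopes $y$ satisfy $|\operatorname{Re}y(v)-b|\ge c>0$. Given a compact segment parallel to $v$, there is a decomposition $V=V_+\oplus V_-$ which is orthogonal near the segment. There the slopes of $V_+$ satisfy $\operatorname{Re}y(v)>b$, and those of $V_-$ satisfy $\operatorname{Re}y(v)<b$.*

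**Proof.** Call the two kinds of slopes high and low. The number $j$ of high slopes is constant, since the regular set is connected. The sums of the high and of the low slopes extend to closed holomorphic forms, with real parts $d\phi_+$ and $d\phi_-$. The two kinds remain separated for all directions in a narrow open cone $\gamma$ about $v$.

Let $w\in\wedge^jV$. Along a regular segment with direction in $\gamma$, the function $\log\|w\|-\phi_+$ is locally a maximum of strictly decreasing functions and at most one constant. Therefore it is nonincreasing in the directions of $\gamma$. Moreover, if it is constant near the start of a regular segment, it is constant along the whole segment. For a given regular segment this happens for some $w\neq0$.

Choose a regular segment $[x_-,x_+]$ such that $U=(x_-+\gamma)\cap(x_+-\gamma)$ contains the given segment. Take a basis orthogonal at both $x_-$ and $x_+$. Let $V_+$ be spanned by the $j$ basis vectors that grow most, and $V_-$ by the others. Let $w_\pm$ generate their determinants.

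Since $w_+$ has maximal growth in $\wedge^jV$, the function $\log\|w_+\|-\phi_+$ has equal values at $x_\pm$. So it is constant on $U$. The function $\log\|w_+\wedge w_-\|-\phi_+-\phi_-$ is constant everywhere. Hence $\log\|w_-\|-\phi_-$ also has equal values at $x_\pm$. It is nondecreasing along $\gamma$, so it too is constant on $U$.

Thus $\|w_+\wedge w_-\|=\|w_+\|\,\|w_-\|$ on $U$. By lemma 1.1 the slopes of $V_+$ are $j$ slopes of $V$. Their sum is the sum of the high slopes, so they are the high slopes. ∎

Suppose that near some point the slopes are given by holomorphic forms with pairwise distinct values. Repeated use of the lemma reduces to a single slope, so the point is regular.

### 2. Tame norms

Given a pluriharmonic norm on $X$, let $\bar L\subset T^*\bar X(\log D)$ be the closure of the union of the slopes and the zero section. Put $L=\bar L|_X$. The norm is *tame* if $\bar L$ is a compact analytic set whose points over $D$ have purely imaginary residues. In this case $\bar L$ is finite over $\bar X$, and its tautological form $\lambda$ is closed.

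Over a small polydisc $B$, the set $\bar L$ is a disjoint union of neighbourhoods $L_y$ of the points $y$ above $x_0$. We call these *clusters*. If $r_1,\dots,r_l$ are the residues of $y$, then on $L_y$
$$\lambda=\sum r_j\,dz_j/z_j+df,\qquad f(y)=0,\tag{1}$$
where $f$ is continuous, and holomorphic on the smooth part.

To see this, pull $\lambda-\sum r_jdz_j/z_j$ back to a resolution of $L_y$. Its residues are constant and vanish over $y$, so it is holomorphic. It restricts to zero on the fibre over $y$, so it has a primitive $f$ vanishing there. The function $f(p)-f(q)$ is locally constant on the fibre product of the resolution with itself over $L_y$. Hence $f$ descends when $B$ is small.

The coefficient of $dz_j/z_j$ in $df$ satisfies a monic equation whose other coefficients vanish on $z_j=0$. So for some $\epsilon>0$,
$$df=\sum_{j\le l}O(|z_j|^\epsilon)\,dz_j/z_j+\sum_{j>l}O(1)\,dz_j.\tag{2}$$
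In particular, a tame norm varies by a bounded factor on any sector of $B\cap X$.

We need two extensions of the work of Gromov and Schoen [GS].

* Breiner, Dees and Mese [BDM, theorems 1.1, 1.3]. A harmonic map to a Euclidean building, not necessarily locally finite, lies locally in an apartment off a closed set of codimension at least $2$. On a complete Kähler manifold of finite volume, if there is an equivariant map of finite energy, then there is a pluriharmonic one.
* Deng and Mese [DM, theorems A, C]. Let $X$ be quasiprojective and $K$ locally compact. A Zariski dense representation in a reductive group over $K$ admits an equivariant pluriharmonic map to the enlarged building. Its multivalued one-form is logarithmic, with purely imaginary residues.

**Theorem 2.1.** *An absolutely irreducible local system $V$ over $K$ has a tame norm, after a finite extension of $K$, in each of the following cases.*

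*(a) $V$ has rank one.*

*(b) The local eigenvalues have absolute value $1$. The residues are then zero.*

*(c) $\bar X$ is projective and $K$ is locally compact.*

**Proof.** (a) By Hodge theory, every class in $H^1(X,\mathbb R)$ is the real part of a logarithmic form with purely imaginary residues. Apply this to $\log|\rho|$.

(b) Cover $\bar X$ by finitely many polydiscs. On each, the monodromy is bounded and preserves a norm $\|\ \|_a$. For a partition of unity $\psi_a$, the norm $\max_a\psi_a\|\ \|_a$ is Lipschitz for a smooth metric on $\bar X$. So it has finite energy for a Poincaré type metric. Apply [BDM] to the building of $PGL_n$, and (a) to the determinant.

The symmetric functions of the slopes are locally bounded, so they extend across the singular set. The slopes are square integrable, so these functions extend across $D$ in a logarithmic frame and the residues vanish.

(c) Extend $K$ and pass to a finite étale Galois cover, so that the monodromy is dense in a split connected reductive group. Compose the map of [DM] with an equivariant map from the building to the space of norms, given on apartments by the weights [L]. Push the resulting tame norm forward to $X$. This gives a tame norm on a local system containing $V$.

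On $\det V$, the logarithm of the ratio of the induced norm to the norm of (a) is bounded and plurisubharmonic. Hence it is constant, and lemma 1.1 applies. ∎

### 3. Local models

From now until the end of chapter III, $V$ is a local system over $K$ with a tame norm. We assume that either all residues vanish, or $K$ is locally compact and contains the local eigenvalues.

**Lemma 3.1.** *On $B\cap X$ there is an orthogonal decomposition $V=\bigoplus_r R_r\otimes V_r$. Here $R_r$ has rank one and slope $\sum r_jdz_j/z_j$, and the slopes of $V_r$ have no residues. The monodromy about $z_j=0$ acts on the summand indexed by $r$ with eigenvalues of absolute value $\exp(2\pi\sqrt{-1}\,r_j)$.*

**Proof.** We may assume that $K$ is locally compact. Work on the universal cover. Choose a combination $v$ of the vectors $\partial/\partial\arg z_j$ which separates the residue vectors, and choose $b$ in one of the gaps.

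Apply lemma 1.2 to longer and longer segments of a line parallel to $v$, and take a limit in the Grassmannians. We get $V_+\oplus V_-$, orthogonal along the line, with growth rates at least $b+c$ on $V_+$ and at most $b-c$ on $V_-$. The growth at the two ends of the line determines $V_\pm$, and it is the same along parallel lines. So the decomposition is independent of the line and invariant under monodromy.

Repeat this for each gap. The last assertion follows from (1) and (2) applied to small loops. It also shows that $R_r$ exists over $K$. ∎

By (2), the norm on $V_r$ converges to a flat norm $\|\ \|_0$ as $x\to x_0$. For $c\in\mathbb R/\log|K^*|$ put
$$M=\{s\in V_r:\|s\|_0\le e^c\}/\{s\in V_r:\|s\|_0<e^c\}.$$
The finitely many nonzero $M$ are called the *models* at $x_0$. They are local systems on $B\cap X$ over the residue field.

The values of $\|\ \|_0$ are discrete. So for $B$ small, $e^{-c}\|\ \|_x$ induces a norm on $M$, and a basis orthogonal for $\|\ \|_x$ is orthogonal for $\|\ \|_0$. Thus the norm on $M$ is pluriharmonic. At regular points its basis vectors satisfy
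$$\log\|s_i\|=\operatorname{Re}f_i,\tag{3}$$
where the $f_i$ are branches of $f$. Indeed, the set of additive constants that could occur is locally constant on the connected regular set, and these constants tend to $0$ at $x_0$. Orthogonal summands of $M$ have the same properties, and we also call them models.

**Lemma 3.2.** *Near $x_0$, a model has a unique orthogonal decomposition $M=\bigoplus M_y$ in which the slopes of $M_y$ come from the cluster $L_y$.*

**Proof.** The clusters involved have equal residues, so they are separated by a vector $v$ in the directions $z_j$, $j>l$. Fix a small $R>0$. For $x$ very close to $x_0$, apply lemma 1.2 to the segment $[x-Rv,x+Rv]$.

All nonzero vectors have norm close to $1$ at $x$. So necessarily $M_-=\{s:\log\|s\|_{x+Rv}<bR\}$, and $M_+$ is described similarly at $x-Rv$. These subspaces are therefore unique and locally constant in $x$. Repeat for each gap. ∎

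Let $E\subset \operatorname{End}V$ be the sheaf of sections of norm at most $1$. For $a\ge0$, let $I^a$ be the ideal of sections of norm less than $e^{-a}$. We use the same notation for models.

Near $x_0$, let $E'\subset E$ consist of the sections preserving the decomposition of lemma 3.1, and let $\bar E$ be the product of the sheaves $E$ of the models. There is a surjective *reduction* $E'\to\bar E$. By discreteness, its kernel lies in $I^\delta$ for some $\delta>0$. For each $a>0$, the kernel contains $E'\cap I^a$ on a smaller neighbourhood of $x_0$.

## II. Gradings

Let $T$ be a line or a circle, and let $h:L\to T$ be continuous. An *$h$-grading* in a sheaf of rings $A$ assigns to each $x$ orthogonal idempotents $e_t(x)\in A_x$, for $t\in h(L_x)$, with sum $1$. For each interval $J\subset T$, the sum $\sum_{t\in J}e_t(x)$ is required to be a section of $A$ over the open set where $h(L_x)$ misses the ends of $J$. Thus a grading in $E$ is an orthogonal decomposition of each fibre, which is refined by the decompositions at nearby points.

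Suppose that $L$ is unramified over $x$. For $y\in L_x$, let $p_y$ be the projection onto the span of the $s_i$ with slope $y$. Modulo $I^0_x$ it does not depend on the basis: a map of norm at most $1$ between pieces of different slopes has norm less than $1$, by the maximum principle. A grading in $E$ or $E/I^a$ is *adapted* if, on a dense open set,
$$e_t\equiv\sum_{h(y)=t}p_y \pmod{I^0}.$$
This condition is compatible with reduction.

### 1. Stokes structures

Let $M$ be a local system over a trivially valued field, on a space with locally defined continuous real functions $a_i$. A *Stokes structure* is a family of norms which is locally an orthogonal sum $\bigoplus M_i$, with norm $e^{a_i}$ on $M_i-\{0\}$. The following lemma is classical [Ma].

**Lemma 1.1.** *Suppose that the space is a compact interval, that the $a_i$ are distinct at its ends, and that each $a_i-a_j$ has at most one zero, where it changes sign. Then a Stokes structure splits globally, and it is determined by its flags at the two ends.*

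**Proof.** Suppose that we have a splitting up to a crossing point $c$. Just before $c$, it differs from a splitting near $c$ by a block triangular matrix. Write this matrix as $g'g''$, where $g'$ only mixes indices with equal $a_i(c)$, and $g''$ is unipotent and only mixes indices with unequal $a_i(c)$.

Pairs that cross at $c$ have not crossed before. So we may modify the first splitting by $g'$ and the second by $g''^{-1}$, and then they agree. This proves existence.

Two splittings with the same flags at both ends differ by a matrix which is triangular for both orders. It only mixes pairs that do not cross, so it preserves all the norms. ∎

**Proposition 1.2.** *Near $x_0$, a model $M$ has a unique adapted $\operatorname{Im}f$-grading in its sheaf $E$.*

**Proof.** Let $f_i$ be the distinct branches of $f$ which occur in $M$. We may assume that there are at least two. Let $B^\circ$ be the complement of a divisor containing $D$, chosen so that on $B^\circ$ the $f_i$ are holomorphic, with distinct values and distinct differentials. On $B^\circ\times\mathbb R$ put
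$$a_i(x,\theta)=\cos\theta\,\operatorname{Re}f_i(x)+\sin\theta\,\operatorname{Im}f_i(x).$$
By (3) and the remark after lemma I.1.2, the given norm is a Stokes structure for $\theta=0$. We claim that, after shrinking $B$, it extends uniquely over any interval of values of $\theta$ containing $0$.

Resolve the divisor to normal crossings, and take a point $p$ over $x_0$. Near $p$, the $f_i$ are holomorphic in roots of the coordinates defining the divisor. Each $f_i-f_j$ vanishes at $p$, and has no zeros off the divisor. So it is a unit times a nonconstant monomial. Let a circle rotate these coordinates simultaneously. Near $p$ the derivative of $\arg(f_i-f_j)$ along the orbits is positive. Thus $a_i-a_j$ has simple zeros on each orbit.

Fix an orbit and a value of $\theta$, and divide the orbit into intervals as in lemma 1.1. Stokes structures on the orbit correspond to flags at the division points, in relative positions prescribed by the orders of the $a_i$. The same description holds for all nearby orbits and nearby $\theta$. So Stokes structures form a locally constant sheaf on the product of the orbit space with $\mathbb R$. This proves the claim near $p$. By uniqueness, the extensions glue along the compact fibre over $x_0$.

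For $x\in B^\circ$ define
$$M_{x,t}=\{s:\log\|s\|_{x,\pi/2}\le t,\ \ \log\|s\|_{x,-\pi/2}\le -t\}.$$
Each pair crosses at most once on $\{x\}\times(-\pi/2,\pi/2)$. Lemma 1.1 gives a splitting there, which extends to the ends by continuity. In terms of it, $M_{x,t}$ is the sum of the $M_i$ with $\operatorname{Im}f_i(x)=t$. Hence these spaces form an orthogonal decomposition for the given norm. Since the norms at $\theta=\pm\pi/2$ are continuous in $x$, we obtain a grading, and it is adapted. It extends to $B\cap X$, because a divisor does not locally disconnect.

Conversely, given an adapted grading, put
$$\log\Big\|\sum s_t\Big\|_{x,\theta}=\max_t\,(\cos\theta\,\log\|s_t\|_x+t\sin\theta),\qquad |\theta|<\pi/2.$$
This family is continuous. Near $(x,\theta)$, with $x\in B^\circ$, it is the orthogonal sum of its restrictions to the spaces $M_{x,t}$. The branches occurring in $M_{x,t}$ have distinct real parts at $x$. So the flag of the given norm on $M_{x,t}$ is constant near $x$. At general nearby points the new norm has the same flag, with values $e^{a_i}$. By continuity this holds at all nearby points.

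The family is therefore a Stokes structure, and it equals the one constructed above. Letting $\theta\to\pm\pi/2$ recovers the grading. ∎

### 2. Approximate gradings

Cover $\bar X$ by finitely many polydiscs, such that (1) holds on a neighbourhood of each closure. Arrange that some smooth point on each component of $D$ lies in only one of the closures. Cover the polydiscs by sectors $U_a$, and take a subordinate smooth partition of unity $\psi_a$ on the real oriented blow-up of $\bar X$ along $D$. When the residues vanish, use the polydiscs themselves and a partition of unity on $\bar X$.

On $L|_{U_a}$ we have the primitive $F_a=\sum r_j\log z_j+f$ of $\lambda$. The differences $F_a-F_b$ are locally constant. By compactness they take finitely many values. Let $A\subset\mathbb C$ be the $\mathbb Q$-span of these values and $\log|K^*|$.

Choose a $\mathbb Q$-linear map $\ell:A\to\mathbb Q$ which is close to $\operatorname{Im}$ and nonzero on $\log|K^*|$. Let $N$ be a common denominator of the numbers $\ell(F_a-F_b)$, and let $T=\mathbb R/N^{-1}\mathbb Z$. The functions
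$$h=\operatorname{Im}F_a+\sum_b\psi_b\cdot(\ell-\operatorname{Im})(F_a-F_b)\tag{4}$$
glue to a map $h:L\to T$. It vanishes on the zero section. When the residues vanish, it extends to $\bar L$.

Near any $y\in\bar L$, each $F_a$ differs from the function $f$ of (1) by a function pulled back from $X$. Hence $h-\operatorname{Im}f$ is, near $y$, the pullback of a smooth function on $X$. In particular, $dh$ assigns to $y\in L_x$ a covector $dh_y\in T^*_xX$. This is continuous in $y$ and uniformly close to $\operatorname{Im}y$.

**Lemma 2.1.** *Suppose that $\ell$ is close enough to $\operatorname{Im}$, and let $J\subset T-\{0\}$ be a closed arc. There is a constant $C$ with the following property. Whenever $y,y'\in L_x$ and $h(y)-h(y')\in J$, there are vectors $v_\pm$ of length at most $C$ such that*
$$\operatorname{Re}(y-y')(v_\pm)<-1,\qquad \pm(dh_y-dh_{y'})(v_\pm)>0.$$

**Proof.** On a neighbourhood of the diagonal in $\bar L\times_{\bar X}\bar L$, independent of $\ell$, we have
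$$h(y)-h(y')=\operatorname{Im}(f(y)-f(y')),\qquad dh_y-dh_{y'}=\operatorname{Im}(y-y').$$
Outside this neighbourhood $|y-y'|$ is bounded below, so the second equation holds up to a small relative error. By the first equation, the condition $h(y)-h(y')\in J$ bounds $|y-y'|$ below. Finally, the real and imaginary parts of $y-y'$ are orthogonal and of equal length. ∎

At $x_0\in\bar X$, decompose each model by lemma I.3.2. Grade each $M_y$ by proposition 1.2, and shift its weights by the function $h-\operatorname{Im}f$. The sum is an adapted $h$-grading in $\bar E$, hence in $E/I^\delta$ for small $\delta$. We call it the *standard germ* at $x_0$.

**Proposition 2.2.** *For some $\delta>0$ there is an adapted $h$-grading in $E/I^{2\delta}$ on $X$ which reduces to the standard germ at every point.*

**Proof.** Since $\bar X$ is compact, it is enough to show that the standard germ at $x_0$ reduces to the standard germ at each nearby point $x_1\in\bar X$. This reduction is defined, because the decomposition of lemma I.3.1 at $x_0$ refines the one at $x_1$.

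The projections of lemma I.3.2 at $x_0$ split each model at $x_1$ into orthogonal summands. The slopes of each summand lie in one cluster $L_y$ at $x_0$. Let $f^1$ denote the primitives (1) at $x_1$. On a cluster $L_{y_1}\subset L_y$ at $x_1$ we have
$$h=\operatorname{Im}f^1+\operatorname{Im}f(y_1)+g,$$
where $g$ is a function on $X$ independent of $y_1$.

The grading splits the summand further, according to the constants $\operatorname{Im}f(y_1)$. On each of the resulting models it is a shift of an adapted $\operatorname{Im}f^1$-grading. By the uniqueness in proposition 1.2, this is the sum of the gradings of its cluster summands. By the uniqueness in lemma I.3.2 and proposition 1.2, the total is the standard germ at $x_1$. ∎

## III. Bending

### 1. A vanishing lemma

Let $H$ be $V$ or $\operatorname{End}V$. For $a\in\mathbb R$, let $H^a$ be the subsheaf of sections of norm less than $e^{-a}$. The grading of proposition II.2.2 grades $H^a/H^{a+2\delta}$ by $T$. In the second case, $e_tme_{t'}$ has weight $t-t'$.

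A sheaf $G$ graded in this way is the direct image of a sheaf $\mathcal G$ on $X\times T$, whose stalk at $(x,t)$ is the part of $G_x$ of weight $t$. For a closed arc $J$, let $G_J$ be the quotient of $G$ by the part with weights outside $J$. Then $R\Gamma(X,G_J)=R\Gamma(X\times J,\mathcal G)$.

We use three facts about microsupports [KS, 3.5, 5.1–5.4].

* In a short exact sequence, the microsupport of each term lies in the union of the other two.
* Suppose that the stalks of a subsheaf of a constant sheaf increase in all directions of an open convex cone. Then the covectors in its microsupport are nonpositive on the cone.
* Suppose that a real function is proper on the support of a sheaf, and that no nonzero multiple of its differential lies in the microsupport. Then the derived direct image is locally constant.

**Lemma 1.1.** *For each $a\in\mathbb R$ and each closed arc $J\subset T-\{0\}$, possibly a point,*
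$$R\Gamma(X,(H^a/H^{a+\delta})_J)=0.$$

**Proof.** Let $Q$ be the sheaf on $X\times(-\infty,a+2\delta)$ whose stalk at $(x,c)$ is $(H^a_x/H_x^{\max(a,c)})_J$. We claim that every covector $\xi+\tau\,dc$ in its microsupport satisfies
$$|\tau|\le C|\xi|,\tag{5}$$
where $C$ is the constant of lemma II.2.1.

Work near $(x_0,c_0)$, with $c_0\ge a$. Put
$$\Lambda=\{m:\|m\|_{x_0}<e^{-c_0}\},\qquad M=\{m:\|m\|_{x_0}\le e^{-c_0}\}/\Lambda.$$
Then $G=H^{\max(a,c)}/\Lambda$ is a subsheaf of the constant sheaf $M$, and there is an exact sequence
$$0\to G_J\to(H^a/\Lambda)_J\to Q\to0.$$
The middle term does not depend on $c$, so its microsupport has $\tau=0$. It remains to prove (5) for $G_J$.

The space $M$ is zero, a model, or a sum of spaces of maps between models. Its grading comes from the standard germ. So $G$ splits into summands indexed by pairs $y,y'\in L_{x_0}$, where $y'=0$ if $H=V$. The weights of such a summand are close to $h(y)-h(y')$. It therefore contributes only if $h(y)-h(y')\in J$.

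Replace $G$ by such a summand. Let $G_-$ and $G_+$ be the subsheaves with weights to the left and to the right of $J$. Then
$$0\to G_-\oplus G_+\to G\to G_J\to0$$
is exact. Take $v_\pm$ as in lemma II.2.1. Along $v_+$, logarithms of norms decrease at a rate greater than $1$, and all weights increase. Hence the stalks of $G$ and $G_+$ increase in the directions of an open convex cone containing $(v_+,1)$ and $(v_+,-1)$. Their microsupports satisfy $\xi(v_+)+|\tau|\le0$, which implies (5). The vector $v_-$ does the same for $G_-$. This proves the claim.

Now let $\psi:X\to[0,\infty)$ be smooth and proper, with $|d\psi|<1/C$. Over $(-\infty,a+2\delta)$, the function $c+\psi(x)$ is proper on the support of $Q$. By (5), the direct image of $Q$ is locally constant. It vanishes below $a$, so it is zero. Taking the stalk at $a+\delta$ gives
$$R\Gamma\big(X,(H^a/H^{\max(a,\,a+\delta-\psi)})_J\big)=0.$$
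Since the metric is complete, there is a decreasing sequence of such $\psi$ which is eventually zero on each compact set. The lemma follows by taking the derived inverse limit. ∎

### 2. Main theorem

**Proposition 2.1.** *There is an adapted $h$-grading in $E$ which lifts that of proposition II.2.2.*

**Proof.** Suppose that the grading has been lifted to $E/I^a$, with $a\ge2\delta$. The ideal $G=I^a/I^{a+\delta}$ of $E/I^{a+\delta}$ has square zero. Let $P_x$ be the set of lifts of the $e_t(x)$ to orthogonal idempotents with sum $1$ in $(E/I^{a+\delta})_x$. It is nonempty. Conjugation makes it a torsor under
$$\bigoplus_{t\ne t'}e_tG_xe_{t'}=\bigoplus_{s\ne0}\mathcal G_{x,s}.$$
Thus $P_x=\prod_{s\neq 0}P_{x,s}$, where $P_{x,s}$ is a torsor under $\mathcal G_{x,s}$.

An element of $P_x$ extends to idempotents near $x$. At a nearby point $x'$, these can be refined to an element of $P_{x'}$. The refinement is unique up to components whose weight $s$ is close to $0$. So an element of $P_x$ determines an element of $P_{x',s'}$ for all $(x',s')$ near $(x,s)$, for any $s\ne0$. These local sections make the $P_{x,s}$ into a $\mathcal G$-torsor on $X\times(T-\{0\})$.

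Exhaust $T-\{0\}$ by closed arcs. Lemma 1.1 gives $H^1(X\times(T-\{0\}),\mathcal G)=0$, so the torsor has a section. This chooses an element of each $P_x$. Continuity at the finitely many points $(x,t-t')$, $t\ne t'$, says that the choices near $x$ refine the choice at $x$. So we have a grading in $E/I^{a+\delta}$.

Iterate. Since $K$ is complete, the idempotents converge in each fibre. The open set on which a sum $\sum_{t\in J}e_t$ is a section does not depend on $a$. Hence the limit is a grading in $E$. ∎

Write $V_x=\bigoplus_tV_{x,t}$ for this grading. Let $\mathcal L$ be the rank one local system of $K[u^{\pm1}]$-modules on $T$ with monodromy $u$. The *bending* of $V$ is the local system $V_u$ with fibres
$$\bigoplus_tV_{x,t}\otimes\mathcal L_t.$$

Explicitly, cover $X$ by open sets $U_a$ over which $h$ omits a point of $T$. Lift $Nh$ over $U_a$ to a real function $h^a$ with values in an open interval of length $1$. On $U_a\cap U_b$, the integers $h^a-h^b$ define a flat orthogonal decomposition $V=\bigoplus_jV^j_{ab}$. We glue copies of $V[u^{\pm1}]$ by multiplying $V^j_{ab}$ by $u^j$.

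If $V$ is given as an orthogonal sum, we grade the summands separately, using the same $h$. Then $V_u$ is the sum of their bendings.

**Theorem 2.2.** *The bending satisfies $V_1=V$ and has the following properties.*

*(a) If $\chi\in K$ and $|\chi|=1$, then $H^*(X,V_\chi)\cong H^*(X,V)$.*

*(b) If the residues vanish, then $V_u\cong V[u^{\pm1}]$ near each point of $D$.*

*(c) There is a number $\kappa\ne0$ with the following property. Give $K(u)$ the Gauss absolute value with $\log|u|=c$, where $|c|$ is small. Then the local eigenvalues of $V_u$ have absolute values $|\mu|^{1+\kappa c}$, where $\mu$ runs over the local eigenvalues of $V$.*

**Proof.** (a) The gluing maps are isometries, so $V_\chi$ has a tame norm. For $a<b$ in $\delta\mathbb Z$, let $\mathcal G$ be the sheaf on $X\times T$ attached to $V^a/V^b$. Then
$$R\Gamma(X,V^a_\chi/V^b_\chi)=R\Gamma(X\times T,\mathcal G\otimes\mathcal L_\chi).$$
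Let $J_0$ be a closed arc with $0$ in its interior. By lemma 1.1 and the Mayer–Vietoris sequence, restriction identifies this complex with $R\Gamma(X\times J_0,\mathcal G)$. The latter does not depend on $\chi$.

Take the derived inverse limit as $b\to\infty$, and then the direct limit as $a\to-\infty$. The result is $R\Gamma(X,V_\chi)$. Indeed, by (2), $X$ has a finite good cover on each member of which the norm varies by a bounded factor. On these sets and their intersections, the sheaves $V^a_\chi$ are interleaved with constant lattices, and the assertion follows from the completeness of $K$.

(b) Here $h$ extends continuously to $\bar L$, so we may take $B\cap X$ as one of the $U_a$.

(c) Fix a component of $D$. Let $P(j)$ be the logarithm of the spectral radius of its monodromy on $\wedge^jV$. Let $P_c(j)$ be the same quantity for $V_u$. Logarithms of Gauss norms of Laurent polynomials are convex in $c$, so $P_c(j)$ is convex in $c$. Evaluation at $u=1$ gives $P_0(j)\ge P(j)$.

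Rescaling the graded pieces by $e^{\pm ch^a}$, with the appropriate sign, defines a continuous norm on $V_u$. Since the grading is adapted, this norm splits at general points, with logarithmic differentials $\operatorname{Re}\lambda\pm cN\,dh$.

Take a small general loop about $D$, near the point that lies in only one polydisc. By (2) and (4), along the loop these forms are
$$\log|\mu|\,\Big(\frac{d\arg z_1}{2\pi}+\kappa c\,\sigma\Big)+o(1).$$
Here $\sigma$ is a bounded closed form of period $1$, and $\kappa=\pm N\ell(e)/e$ for any nonzero $e\in\log|K^*|$. The expression in parentheses is positive when $|c|$ is small. Integrating and shrinking the loop gives $P_c(j)\le(1+\kappa c)P(j)$.

A convex function that lies below an affine function and meets it at an interior point is equal to it. So equality holds for all $j$. ∎

Semisimplification does not decrease the dimension of cohomology. Thus if $V$ lies in $\Sigma^i_m$, part (a) shows that $V_u$ defines a $\mathbb G_m$-curve in $\Sigma^i_m$. If $V$ lies in only one component, the curve stays in that component.

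## IV. Structure of the Loci

### 1. Moments

Approximate the $(\dim X-1)$st power of a Kähler form by a closed form with rational class, and multiply by a positive integer. We get a closed form $\eta$ with integral class, such that $\operatorname{Re}y\wedge\operatorname{Im}y\wedge\eta>0$ for all nonzero $(1,0)$-covectors $y$.

Represent the dual homology class by a map from a closed connected oriented surface $S$ to $\bar X$, transverse to $D$. Let $S^\circ$ be the preimage of $X$. Its fundamental group has generators $a_i,b_i,c_j$ with the relation $\prod[a_i,b_i]\prod c_j=1$, where the $c_j$ encircle the punctures.

Fix an algebraically closed field $F_0$ and matrices $J_j\in GL_n(F_0)$. Let $R$ be a field containing $F_0$, or a Laurent polynomial ring over such a field. A *framing* of $\rho:\pi_1(X)\to GL_n(R)$ is a choice of $g_j\in GL_n(R)$ with $\rho(c_j)=g_jJ_jg_j^{-1}$.

The Steinberg group $St(R)$ is the universal central extension of $SL(R)$, and its kernel is $K_2(R)$ [M]. For $g\in GL_n(R)$, let $\tilde g$ be a lift of $g\oplus{}^tg^{-1}$. Fix the lifts $\tilde J_j$ in $St(F_0)$. For a framed representation put
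$$\Omega(\rho)=\prod_i\big[\widetilde{\rho(a_i)},\widetilde{\rho(b_i)}\big]\ \prod_j\tilde g_j\tilde J_j\tilde g_j^{-1}\in K_2(R).$$
This is invariant under conjugation and functorial in $R$.

A real valuation $w$ on a field $R$ defines a homomorphism $K_2(R)\to\wedge^2_{\mathbb Q}\mathbb R$, by $\{a,b\}\mapsto w(a)\wedge w(b)$. Let $\Omega_w(\rho)$ be the image of $\Omega(\rho)$.

**Lemma 1.1.** *If $w$ is trivial on $F_0$, then $\Omega_w(\rho)$ does not depend on the framing.*

**Proof.** We may assume that $R$ is algebraically closed. A change of framing multiplies $\Omega$ by commutators $[\tilde g,\tilde J_j]$, where $g$ commutes with $J_j$. Such commutators are bimultiplicative, so we may treat the Jordan components separately.

Two semisimple components contribute a product of symbols with one entry in $F_0$ [M, §8]. These are killed by $w\wedge w$. In positive characteristic a unipotent component has finite order, so it contributes nothing. In characteristic zero it lies on an additive one-parameter group commuting with the other matrix. It then contributes nothing because $K_2(R[t])=K_2(R)$. ∎

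For a field $F$, we have $K_2(F[u^{\pm1}])=K_2(F)\oplus\{u,F^*\}$ [We, V.6]. So a framed representation $\rho_u$ over $F[u^{\pm1}]$ satisfies
$$\Omega(\rho_u)=\Omega(\rho_1)\cdot\{u,x\}\tag{6}$$
for a unique $x\in F^*$. We call $x$ its *moment*.

**Proposition 1.2.** *Suppose that $K\supset F_0$ and that the absolute value is trivial on $F_0$. Let $V$ be framed, with unbounded monodromy and a tame norm without residues. Frame $V_u$ by theorem III.2.2(b). If $\ell$ is close enough to $\operatorname{Im}$, then the moment of $V_u$ satisfies $|x|\ne1$.*

**Proof.** Relative determinants of $K[[u]]$-lattices define a central extension of $SL(K((u)))$ by $K^*$. It splits over the stabilizer of each lattice. Commutators of diagonal matrices in it are given by tame symbols [ADK]. So, up to sign, it is obtained from the Steinberg extension by the tame symbol.

By (6), $x^{\pm1}$ is therefore the obstruction to lifting $V_u\oplus V_u^*$ to this extension over $S^\circ$, with the lifts near the punctures prescribed by the framing.

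Take the sets $U_a$ in the construction of $V_u$ from a good cover of $\bar X$, and use one of them for the framing at each puncture. The lattice $V[[u]]$ and its dual give a lift over each $U_a$. These include the prescribed lifts. On $U_a\cap U_b$ the two lifts differ by the square of the rank one local system
$$\Delta_{ab}=\bigotimes_j(\det V^j_{ab})^{\otimes j}.$$
The isomorphisms $\Delta_{ab}\otimes\Delta_{bc}\cong\Delta_{ac}$ are isometries, because the grading is orthogonal.

Let $\phi_{ab}$ be the logarithm of the norm of a flat section of $\Delta_{ab}$. It is single valued, since the local eigenvalues have absolute value $1$. The Čech coboundary of $\phi$ is a real $2$-cocycle on $\bar X$, and $\log|x|$ is $\pm2$ times its value on $S$.

Let $\alpha_a$ be the direct image, as a current, of $h^a\operatorname{Re}\lambda$ from a resolution of $\bar L$. Here the branches are counted with the multiplicities of the slopes. Since the grading is adapted, $d\phi_{ab}=\alpha_a-\alpha_b$. So the cocycle has, up to sign, the class of the globally defined current $d\alpha_a$. Therefore
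$$\log|x|=\pm2N\int_L\operatorname{Re}\lambda\wedge dh\wedge\eta.$$
As $\ell\to\operatorname{Im}$, the integral tends to $\int_L\operatorname{Re}\lambda\wedge\operatorname{Im}\lambda\wedge\eta$. This is positive unless all slopes vanish. In that case the norm would be flat and the monodromy bounded. ∎

### 2. Chains

The support loci are defined over the prime field, so we may take $k$ to be its algebraic closure. Let $W$ be a component, and let $F$ be an algebraic closure of $k(W)$. Let $\rho$ be a semisimple representation over $F$ giving the generic point. Any point of $W$ over an extension field which lies above the generic point will be called *generic*. A generic point lies on no other component.

Let $F_0\subset F$ be the algebraic closure of the field generated over $k$ by the local eigenvalues of $\rho$. Let $W_0\subset W_{F_0}$ be the closure of $\rho$ over $F_0$. It is a component of the geometric generic fibre of the map in the second theorem of the introduction. Put
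$$d_0=\operatorname{trdeg}(F_0/k),\qquad d_1=\dim W_0,$$
so that $d_0+d_1=\dim W$.

Take $J_j$ to be the Jordan form of $\rho(c_j)$. A *vertical curve* is a framed representation $\rho_u$ over a Laurent polynomial ring such that:

* $\rho_1=\rho$, and $\rho_u$ is a direct sum of deformations of the irreducible summands of $\rho$;
* it maps $\mathbb G_m$ into $W$;
* its local eigenvalues are constant.

Its generic member is semisimple. Its closure over $F_0$ contains $W_0$ and has dimension at most $d_1$, so the curve lies in $W_0$.

**Lemma 2.1.** *There are $d_1$ vertical curves over $F$ whose moments are algebraically independent over $F_0$.*

**Proof.** Let $F'\subset F$ be the algebraic closure of the field generated by $F_0$ and all the moments. Suppose that $F'\ne F$. A semisimple representation is determined by its characteristic polynomials, so some coefficient of one of these is transcendental over $F'$.

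Choose a finitely generated extension $F_1\subset F$ of $F'$ over which $\rho$, its summands and a framing are defined. Choose a discrete valuation of $F_1$, trivial on $F'$, at which this coefficient has a pole. Let $K$ be the completion. Then $\rho$ is unbounded over $K$, while its local eigenvalues have absolute value $1$. By theorem I.2.1(b), theorem III.2.2 and proposition 1.2, there is a vertical curve over $\bar K$ with moment $x\notin F'$.

Embed $F$ in $\bar K$ over $F_1$. The curve, its framing and the identity (6) are defined over a finitely generated $F$-subalgebra of $\bar K$. On the corresponding variety, $x$ is either a constant outside $F'$, or takes all but finitely many values in $F$. So we can specialize to a vertical curve over $F$ with moment outside $F'$. This is a contradiction. ∎

**Proposition 2.2.** *The two coordinates of the generic point of $W_0\times W_0$ are joined by a chain of $d_1$ $\mathbb G_m$-curves in $W_0$, meeting at generic points.*

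**Proof.** Write $d=d_1$. Choose an irreducible variety $W'$, finite and flat over an open subset of $W_0$, over which the curves of lemma 2.1 are defined. They give morphisms $\beta_j:W'\times\mathbb G_m\to W_0$ and moments $x_j$ on $W'$.

Consider the scheme of tuples $(p_1,\dots,p_d,u_1,\dots,u_d)$ in $W'^d\times\mathbb G_m^d$ such that $p_{j+1}$ lies over $\beta_j(p_j,u_j)$ for $j<d$. It is flat and quasifinite over the space of $(p_1,u_1,\dots,u_d)$. Let $P$ be an irreducible component containing the diagonal $\{(p,\dots,p,1,\dots,1)\}$. Then $\dim P=2d$.

The diagonal is a component of the fibre $u_1=\dots=u_d=1$, and the $x_j$ are algebraically independent on it. So the $2d$ functions $u_j$, $x_j(p_j)$ define a map which is quasifinite at a general point of the diagonal. They are therefore algebraically independent on $P$.

Choose a real valuation $w$ on the algebraic closure of $F_0(P)$, trivial on $F_0$, for which these functions have $\mathbb Q$-linearly independent values. Let $\rho'$ and $\rho''$ be the semisimple representations at the two ends of the generic chain. By (6) and lemma 1.1,
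$$\Omega_w(\rho'')-\Omega_w(\rho')=\sum_jw(u_j)\wedge w(x_j(p_j)).$$
The right side has rank $2d$.

Let $F_2$ be the algebraic closure of the field generated over $F_0$ by the two end points in $W_0$. Up to conjugation, $\rho'$ and $\rho''$ can be defined and framed over $F_2$. So the left side lies in $\wedge^2w(F_2^*)$. Hence
$$2d\le\dim_{\mathbb Q}w(F_2^*)\le\operatorname{trdeg}(F_2/F_0).$$
Thus the pair of end points is generic in $W_0\times W_0$. ∎

The components of the geometric generic fibre are conjugate. Spreading out the chain therefore proves the second theorem of the introduction. It remains to move the local eigenvalues.

**Proposition 2.3.** *Suppose that $\bar X$ is projective or $n=1$. Let $\rho'$ be a generic point of $W$ over an algebraically closed field $F'\supset F$. Suppose that its local eigenvalues have transcendence degree $e<d_0$ over $F$. Then, over an extension of $F'$, there is a $\mathbb G_m$-curve in $W$ through $\rho'$ whose generic local eigenvalues have transcendence degree greater than $e$ over $F$.*

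**Proof.** Let $Z$ be the closure over $F$ of the tuple of local eigenvalues of $\rho'$. It has dimension $e$. For each ordered set of $e+1$ coordinates, fix a nonzero polynomial relation among them on $Z$. The differences of exponents in these relations define finitely many hyperplanes in $\mathbb R^{e+1}$.

Choose local eigenvalues $\mu_0,\dots,\mu_e$ of $\rho'$ which are algebraically independent over $k$. Choose a finitely generated field over which $W$, the summands of $\rho'$ and its local eigenvalues are defined. The fields $\mathbb Q_p$ and $\mathbb F_p((t))$ have infinite transcendence degree. So we can embed this field in a locally compact field $K$, in such a way that the vector $\nu=(\log|\mu_j|)_j$ lies on none of the hyperplanes.

After a finite extension of $K$, theorem I.2.1 gives a tame norm. Bend, and extend the absolute value to a field containing both $K$ and $F'$. The resulting curve lies in $W$.

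Suppose that it does not have the required property. Some ordering of its generic local eigenvalues specializes to the given tuple. The closure over $F$ of this ordered tuple contains $Z$ and has dimension at most $e$, so it equals $Z$. Hence these eigenvalues satisfy the chosen relations.

By theorem III.2.2(c), for each small $c$ some $e+1$ of them have logarithmic absolute values $(1+\kappa c)\nu$. Two terms of the corresponding relation must have equal absolute value. The same two terms of the same relation occur for two different values of $c$. Therefore $\nu$ lies on one of the hyperplanes, a contradiction. ∎

**Theorem 2.4.** *Suppose that $X=\bar X$, or that $\bar X$ is projective, or that $n=1$. Over some extension of $k$, the two coordinates of the generic point of $W\times W$ are joined by a chain of at most $\dim W$ $\mathbb G_m$-curves in $W$, meeting at generic points.*

**Proof.** If $X=\bar X$, then $d_0=0$ and proposition 2.2 applies. Otherwise start at $\rho$ and apply proposition 2.3 at most $d_0$ times. We reach a generic point $\rho'$ whose local eigenvalues have transcendence degree $d_0$ over $F$.

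Now apply proposition 2.2 with $\rho'$ in place of $\rho$. After $d_1$ more steps we reach a point $\rho''$ with the same local eigenvalues as $\rho'$, and of transcendence degree $d_1$ over a field containing all the previous data. So $\rho''$ has transcendence degree $d_0+d_1$ over $F$. Hence $(\rho,\rho'')$ is generic in $W\times W$. ∎

The chain is defined over a finitely generated $k$-algebra whose spectrum dominates $W\times W$. Specializing it proves the first theorem of the introduction.

**Corollary 2.5.** *Under the same hypotheses, the closure $Z$ of the image of any morphism from $W$ to an algebraic torus is a translate of a subtorus. In particular, $W$ is a translate of a subtorus when $n=1$.*

**Proof.** Each curve of the chain maps to a coset of a one-parameter subgroup, passing through a generic point of $Z$. The subgroup is defined over $k$, so it stabilizes $Z$. Thus two independent generic points of $Z$ differ by an element of its stabilizer. ∎

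**Corollary 2.6.** *Under the same hypotheses, with $k=\mathbb C$, the Kobayashi pseudodistance of $W$ vanishes. Any resolution $\tilde W$ of $W$ has logarithmic Kodaira dimension at most $0$.*

**Proof.** The pseudodistance is continuous and vanishes along $\mathbb G_m$-curves. This gives the first assertion.

Each curve of the chain lifts to $\tilde W$ and spreads out to a dominant morphism $Y\times\mathbb G_m\to\tilde W$. The logarithmic cotangent bundle of $Y\times\mathbb G_m$ is trivial along the compactified fibres $\mathbb P^1$. So the ratio of two nonzero logarithmic pluricanonical forms of the same degree is constant along each curve. By theorem 2.4 it is constant. ∎
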